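\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{thmthree}{Theorem 3}
\newtheorem*{mainlemma}{Main Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}

\title{Minimax problems for algebraic cycles and Perrin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The least degree of a codimension two cycle through $p$ general points of $\PP^n$, $n\ge3$, is $(n!\,p)^{2/n}+O(p^{1/n})$. For space curves this proves Perrin's conjecture that complete intersections are asymptotically optimal. The same formula gives the least degree of a $p$-sweepout by real algebraic cycles, and it extends to a Weyl law on every smooth projective variety. In all codimensions, we show that real algebraic cycles solve each of Guth's minimax problems up to a dimensional constant.
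\end{abstract}
\maketitle

How large must the degree of a curve be if it is to pass through $p$ general points? In the plane, the curves of degree $d$ form a linear system, and the answer is about $\sqrt{2p}$. In 3-space, linear algebra gives only an upper bound. If $s^3/6$ is a little larger than $p$, then two surfaces of degree $s$ pass through the points, and they meet in a curve of degree $s^2\approx(6p)^{2/3}$. Most space curves are not complete intersections, and one would like to know whether some of them do better. We will show that asymptotically they do not.

This question is one of a family of minimax problems. Let $Z(k,n)$ be the space of mod 2 relative flat $k$-cycles in the unit $n$-ball, $1\le k<n$. Let $a(k,n)\in H^{n-k}(Z(k,n))$ be the class which tests whether a family sweeps out the ball. A family $F:X\to Z(k,n)$ \emph{detects} a class $\alpha$ if $F^*\alpha\ne0$. The minimax volume $\VV(\alpha)$ is the infimum, over such families, of the largest volume in the family. Gromov \cite{Gro} showed that $\VV(a(k,n)^p)$ has order $p^{(n-k)/n}$, and Guth \cite{Gu} estimated $\VV$ on towers of Steenrod squares.

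By the work of Lawson \cite{Law} and Lam \cite{Lam}, these classes can be detected by families of real algebraic cycles. Guth asked for the least degree $\DD(\alpha)$ in which this can be done. In particular he asked whether $\DD(\alpha)\le C(k,n)\VV(\alpha)$, which would say that algebraic cycles are about as efficient as arbitrary ones.

Our first theorem finds $\DD$ asymptotically for cup powers in codimension two. For a complex projective variety $M$ with a fixed embedding, let $d_M(p)$ be the least $d$ such that any $p$ points of $M$ lie on an effective cycle of codimension two and degree at most $d$. It makes no difference if we ask this only for general points.

\begin{thmone}
For each $n\ge3$, both $d_{\PP^n}(p)$ and $\DD(a(n-2,n)^p)$ are equal to
$$(n!\,p)^{2/n}+O(p^{1/n}).$$
In particular, a curve of degree $d$ in $\PP^3$ passes through at most $\frac16d^{3/2}+O(d)$ general points, and the constant $\frac16$ is sharp.
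\end{thmone}

The curves may be singular or reducible. The asymptotic optimality of complete intersections in $\PP^3$ is a conjecture of Perrin \cite{P} from 1987; we follow the formulation in \cite{Le} and \cite{LX}. Perrin obtained the constant $\frac12$ for smooth curves, and Lehmann \cite{Le} obtained $\frac{3.54}{6}$ for all curves.

The constant is the same on every variety.

\begin{thmtwo}
Let $M$ be a smooth complex projective variety of dimension $n\ge3$. Then
$$d_M(p)=(n!\,p)^{2/n}(\deg M)^{(n-2)/n}+O(p^{1/n}).$$
\end{thmtwo}

This is an algebraic counterpart of Gromov's Weyl law for minimax volumes, which was proved in \cite{LMN}, \cite{GL}, \cite{St} and \cite{W}. To our knowledge, the constant in that law has been computed only for curves on surfaces \cite{CM}.

Following a suggestion of Debarre, Ein, Lazarsfeld and Voisin, Lehmann \cite{Le} defined the \emph{mobility} of a numerical class $\beta$ of codimension $c$. It is $\operatorname{mob}(\beta)=\limsup n!\,p_m/m^{n/c}$, where $p_m$ is the largest number of general points on an effective cycle of class $m\beta$. Theorem 2 settles the conjecture of Lehmann and Xiao \cite[Conjecture 1.4]{LX} in dimension three.

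\begin{corollary}
If $H$ is an ample divisor on $M$, then $\operatorname{mob}(H^2)=H^n$. If $n=3$, then every pseudo-effective curve class $\beta$ has
$$\operatorname{mob}(\beta)=\inf_{H\text{ ample}}(H\cdot\beta)^{3/2}(H^3)^{-1/2}.$$
\end{corollary}

The upper bounds for the mobility follow at once from Theorem 2, applied to a very ample multiple of $H$. The lower bounds are in \cite{Le} and \cite[Theorem 1.3]{LX}.

Our last theorem answers Guth's question for all classes and all codimensions.

\begin{thmthree}
There is a constant $C(n)$ such that every non-zero class $\alpha\in H^m(Z(k,n))$, $m>0$, obeys
$$C(n)^{-1}\VV(\alpha)\le\DD(\alpha)\le C(n)\VV(\alpha).$$
\end{thmthree}

The first inequality is the Crofton formula. The second was known in special cases such as $\alpha=a(n-1,n)^p$ \cite{Gu}.

Two examples show what a proof of Theorem 1 has to deal with.

\begin{example} Plane curves in $\PP^3$. \end{example}

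The plane curves of degree $d$ depend on about $d^2/2$ parameters, far more than the $d^{3/2}/3$ parameters of the complete intersections above. Yet they pass through only three general points. So a bound for the dimension of the Chow variety will not do.

\begin{example} Determinantal curves. \end{example}

A $t\times(t+1)$ matrix of forms of large degree $e$ drops rank along a curve of degree $d=me^2$, where $m=t(t+1)/2$. There are about $me^3/3$ parameters, which leaves room for $d^{3/2}/(6\sqrt m)$ points. Thus many families have the same order of growth, and the whole problem lies in the constant.

\vskip5pt

Here is the idea of the proof for curves. A curve of degree $d=s^2$ through $p$ general points has at least $2p$ independent normal vector fields. We sort them by their order of vanishing along a generic plane, and let $L_j$ be the space of leading coefficients of order $j$. The plane meets the curve in $d$ conjugate points, which we treat as one point with coordinates $x,y$ in a field $K$ of degree $d$. So $L_j\subset K^2$. Tilting the plane shows that $xL_{j+1}$ and $yL_{j+1}$ lie in $L_j$. We think of $L_{j+1}$ as the interior of $L_j$. Abel's theorem shows that $L_3$ is isotropic, so it fills at most half of $K^2$. The main step is an isoperimetric inequality which gives $\dim L_j\le(s-j)^2+O(s)$. Summing, we get $2p\le s^3/3+O(s^2)$. The inequality has two exceptional cases. In one the curve lies on a surface of degree less than $s$, and in the other a rank one quotient of the normal bundle receives few of our vector fields. Both cases are handled directly.

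For the upper bounds on $\DD$ we use complete intersections. The zero set of several polynomials does not vary continuously when it acquires an excess component, so we have to blow up the parameter space. This changes the class $a(k,n)$. We show that one characteristic number is unaffected, and that the others form a triangular system. To compare with $\VV$ we need volume bounds without the $\epsilon$-loss in \cite{Gu}, and we get them by refining Guth's argument.

We do not determine the constant in codimension three or more. Our construction gives $\DD(a(k,n)^p)\le(1+o(1))(n!\,p)^{(n-k)/n}$, and we expect that this is sharp.

Section 1 sets up the spaces of cycles. Section 2 proves the isoperimetric inequality. Section 3 proves the lower bound for $d_{\PP^n}(p)$ and Theorem 2; this algebraic argument can be read independently of the topology. Section 4 bounds volumes from below. Section 5 constructs the algebraic families and finishes Theorems 1 and 3.

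\vskip3pt

Notation: Singular homology and cohomology have $\mathbb Z_2$ coefficients. We put $c=n-k$ and $a=a(k,n)$, and $B$ is the unit ball. The constants in $C$, $\lesssim$ and $\asymp$ depend only on $n$ unless we say otherwise.

\section{Spaces of algebraic cycles}

For flat cycles we refer to \cite[Section 1]{Gu} and \cite{Fl}. Parameter spaces may be taken to be finite complexes. If $z\in Z(k,n)$ and $B(b,r)\subset B$, let $z_{b,r}$ be the restriction of $z$ to $B(b,r)$, rescaled to the unit ball. It is continuous in $(z,b,r)$. Restricting a family to continuously varying balls does not change its homotopy class, since the balls can be expanded to $B$.

Let $Ch_d$ be the Chow variety of effective $k$-cycles of degree at most $d$ in $\PP^n_\CC$. A \emph{real algebraic cycle} is a point $Z$ of $Ch_d(\RR)$. Each conjugation-invariant component of $Z$ has a real locus, whose $k$-dimensional part is a mod 2 cycle \cite{BH}. Adding these with their multiplicities and restricting to $B$, we get $\rho(Z)\in Z(k,n)$. We define $\DD(\alpha)$ to be the least $d$ such that $\rho:Ch_d(\RR)\to Z(k,n)$ detects $\alpha$.

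\begin{lemma}
The map $\rho$ is continuous, and $\rho(Z)$ has volume $\lesssim d$.
\end{lemma}

\begin{proof}
For almost every real affine $c$-plane $L$, the slice of $\rho(Z)$ by $L$ is the mod 2 sum of the real points of $Z\cdot L_\CC$ in $B$. The Crofton formula gives the volume bound. Suppose that $Z_i\to Z$. Then $Z_i\cdot L_\CC\to Z\cdot L_\CC$ for almost every $L$. The non-real points come in conjugate pairs, so the slices of $\rho(Z_i)$ converge mod 2 to those of $\rho(Z)$. By the compactness theorem, every subsequence of $\rho(Z_i)$ has a rectifiable limit point. This limit has the same slices as $\rho(Z)$ for almost every $L$, so it is $\rho(Z)$.
\end{proof}

We say that a closed set \emph{carries} a cohomology class if the class vanishes on its complement. A set which carries $u$ carries the Steenrod squares of $u$. The intersection of carriers of $u$ and $u'$ carries $uu'$.

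Let $F:X\to Ch_d(\RR)$ be a family, let $H$ be an open ball with closure in the interior of $B$, and put
$$\cN=\{(x,b)\in X\times H: b\in F(x)\}.$$
For small $r$, the map $(x,b)\mapsto\rho(F(x))_{b,r}$ is zero on the open set where $b$ has distance more than $r$ from the real points of $F(x)$. Pulling back $a$, we get a class relative to this open set. These classes are compatible as $r\to0$, and the open sets exhaust the complement of $\cN$. As our coefficients are a field, they define a class
\begin{equation}\label{support}
A\in H^c(X\times H,\,X\times H\setminus\cN)
\end{equation}
which lifts the pullback of $a$.

In particular, a family which detects $a^p$ has a member through any $p$ points of $H$. The $p$-tuples lying on a cycle of degree at most $d$ form a Zariski closed set. Hence
\begin{equation}\label{dD}
d_{\PP^n}(p)\le\DD(a(n-2,n)^p).
\end{equation}

For Steenrod squares we use the Vanishing Lemma of \cite[Section 4]{Gu}. Write $Sq_iu=Sq^{\deg u-i}u$. The lemma says that if $\mathcal A\subset S^i\times X$ carries the pullback of $u$, then $Sq_iu$ is carried by the set of $x$ such that $(\theta,x),(-\theta,x)\in\mathcal A$ for some $\theta$. To iterate it, define a \emph{tree} in $\Theta=S^{i_1}\times\dots\times S^{i_P}$ to be a set $(\{\theta\}\times\tau_+)\cup(\{-\theta\}\times\tau_-)$, where $\tau_\pm$ are trees in $S^{i_2}\times\dots\times S^{i_P}$. When $P=0$, a tree is a point. Applying the lemma to one factor at a time, starting with the last, gives the following.

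\begin{lemma}\label{trees}
If $\mathcal A\subset\Theta\times X$ carries the pullback of $u\in H^*(X)$, then $Sq_{i_1}\cdots Sq_{i_P}u$ is carried by the set of $x$ such that $\tau\times\{x\}\subset\mathcal A$ for some tree $\tau$.
\end{lemma}

A \emph{tower} is a sequence $q=(q_1\le\dots\le q_c)$ of powers of two, with $q_1\ge q_0=1$. We put $2^{Q_i}=q_{i+1}/q_i$ and
$$x_q=Sq_0^{Q_0}\cdots Sq_{c-1}^{Q_{c-1}}a\in H^{q_1+\dots+q_c}(Z(k,n)).$$
We define $1\le\lambda_1\le\dots\le\lambda_c$ and the weight $w(q)$ by
\begin{equation}\label{lambda}
\lambda_1\cdots\lambda_{j-1}\lambda_j^{n-j+1}=q_j,\qquad
w(q)=\prod_{j=1}^c\lambda_j=\prod_{i=0}^{c-1}2^{\frac{c-i}{n-i}Q_i}.
\end{equation}
For a finite set $S$ of towers, let $x_S=\prod_{q\in S}x_q$ and $w(S)=\sum_{q\in S}w(q)$. By Almgren's theorem (see \cite{A}, and \cite{GL} for mod 2 cycles), $Z(k,n)$ is weakly equivalent to $K(\mathbb Z_2,c)$. By Serre \cite{Se}, its cohomology is the polynomial ring on the $x_q$ with $q_1=1$. Therefore the $x_S$ form a basis.

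\section{An isoperimetric inequality in a field}

Let $K_0$ be a field of characteristic zero, and let $K=K_0(x,y)$ be an extension of finite degree $d$. Put $s=\sqrt d$. In this section $C$ is an absolute constant, $s\ge100$, and we assume:

\vskip3pt
$(*)$ No non-zero polynomial over $K_0$ of degree less than $s-1$ vanishes at $(x,y)$.
\vskip3pt

Subspaces and dimensions are over $K_0$, except that a \emph{$K$-line} is a one-dimensional subspace over $K$. Let $R$ be the span of $1,x,y$. A \emph{pair} $(U,V)$ consists of subspaces of $K^r$ with $RU\subset V$, and its \emph{gap} is $h=\dim V-\dim U$. A \emph{chain} is a sequence of subspaces with $RV_{j+1}\subset V_j$ for $j\ge0$. A subspace $V\subset K^2$ is \emph{isotropic} if some non-zero linear functional on $K$ kills $\det(v,v')$ for all $v,v'\in V$. In that case $\dim V\le d$.

\begin{mainlemma}
Let $V_0\supset V_1\supset\cdots$ be a chain.

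1. If $V_0\subset K$ and $\dim V_0\le\frac12(s+3)^2$, then $\dim V_j\le\frac12(s-j+C)_+^2$.

2. If $V_0\subset K^2$ is isotropic and meets every $K$-line in dimension at most $d/2$, then $\dim V_j\le(s-j)^2+Cs$, and $V_j=0$ for $j\ge s+C$.
\end{mainlemma}

We attach a sheaf to each pair. The point $(x,y)$ defines a closed point $\gamma$ of $\PP^2_{K_0}$ with residue field $K$. We identify $R$ with the linear forms and regard $K^r$ as a skyscraper sheaf at $\gamma$. Let $M$ be the graded module over $\operatorname{Sym}R$ generated by $V$ in degree zero, with the linear relations
$$\ell\otimes\ell'u=\ell'\otimes\ell u\qquad(\ell,\ell'\in R,\ u\in U).$$
Let $\cE$ be its sheaf. It is generated by $V$, and it has a map $\phi:\cE\to K^r$ which is the identity on $V$. Each $u\in U$ defines a section of $\cE(-1)$, equal to $(\ell u)/\ell$ where $\ell\neq0$. Let $\cT$ be the torsion subsheaf of $\cE$, let $\cT_0$ be the largest subsheaf of finite length, and let $\cG=\cE/\cT$.

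Choose a general $z\in R$, and let $L$ be the line $z=0$. In $M/zM$, the subspace $zU$ is killed by all linear forms. Dividing by it, we get a module $\bar M$ over a polynomial ring in two variables. It is generated by the $h$-dimensional space $V/zU$, with linear relations. By Kronecker's classification of pencils of matrices, $\bar M$ is a direct sum of modules of three kinds. Their dimensions in degree $m\ge0$ are
$$(f_i-m)_+,\qquad e_i,\qquad b_i+m,$$
and their sheaves are $0$, a torsion sheaf of length $e_i$, and $\cO_L(b_i-1)$. The last two kinds agree with the sections of their sheaves in degrees $m\ge0$. Let $f,e,b$ be the sums of the $f_i,e_i,b_i$. Then
$$h=f+e+b,\qquad \dim H^0(\cT|_L)=e,\qquad \cG|_L=\bigoplus\cO_L(b_i-1).$$
Filtering sections by their order of vanishing along $L$ gives
\begin{equation}\label{sections}
h^0(\cG)\le\sum_i b_i(b_i+1)/2.
\end{equation}

\begin{lemma}\label{torsion}
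Suppose that $V$ meets every $K$-line in dimension at most $\mu$. If $\phi(\cT)\ne0$, then $f+e\ge\min\bigl(s-1,\sqrt{2(d-\mu)}\bigr)$.
\end{lemma}

\begin{proof}
If the support of $\cT$ contains a curve through $\gamma$, then $e\ge s-1$ by $(*)$. Otherwise $\cT=\cT_0$ near $\gamma$, so the image of $H^0(\cT_0)$ in $K^r$ contains a $K$-line. Let $Q_m$ be the cokernel of $M_m\to H^0(\cE(m))$. It follows that $\dim Q_0\ge d-\mu$.

For $m\ge1$, the snake lemma shows that the kernel of $z:Q_{m-1}\to Q_m$ is a quotient of the kernel of $\bar M_m\to H^0(\cE|_L(m))$. Since $Q_m=0$ for large $m$, we get $\dim Q_0\le\sum_{m\ge1}\sum_i(f_i-m)_+\le f^2/2$.
\end{proof}

\begin{proof}[Proof of part 1 of the Main Lemma]
Write $\dim V_j=\rho_j^2/2$, and consider the pair $(V_{j+1},V_j)$. If $\phi(\cT)=0$, then $V_j$ embeds in $H^0(\cG)$, and (\ref{sections}) gives $h\ge\rho_j-\frac12$. Otherwise Lemma \ref{torsion} gives $h\ge s-4$. Hence
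$$\rho_j^2-\rho_{j+1}^2\ge2\min(\rho_j-\tfrac12,\,s-4).$$
We start with $\rho_0\le s+3$. While $\rho_j\ge s-4$, it drops by at least $\frac12$ at each step. After that, $\rho_{j+1}\le(\rho_j-1)_+$.
\end{proof}

We record a consequence. Let $R^m\subset K$ be the span of the monomials of degree at most $m$, and let $m_0=\lceil s\rceil-2$. By $(*)$, $\dim R^{m_0}\ge s(s-1)/2$. The annihilators of the $R^{m_0+j}$ under the trace form make a chain, to which part 1 applies. So $\dim R^m\ge d-\frac12(2s-m+C)^2$ for $m_0\le m\le2s$. If $I_\gamma$ is the ideal sheaf of $\gamma$, this gives
\begin{equation}\label{hilbert}
h^0(I_\gamma(m))\le(m-s)_+^2+Cs\qquad\text{for }m\le2s.
\end{equation}

The next lemma is the place where isotropy gives more than a bound on dimension. The argument with a complex that is exact off a curve comes from \cite{GLP}; compare also the results on products of linearly presented ideals in \cite{EHU}.

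\begin{lemma}\label{isotropic}
If $V\subset K^2$ is isotropic, $V$ does not lie in a $K$-line, and $\cG=0$, then $h\ge2(s-1)$.
\end{lemma}

\begin{proof}
The sheaf $\cE$ has a presentation $\cO(-1)^N\to V\otimes\cO$. Its tensor square is a complex $P_2\to P_1\to P_0$ with cokernel $\cE\otimes\cE$, where $P_i$ is a sum of copies of $\cO(-i)$. Off the support of $\cE$, the presentation is locally split surjective, and so the complex is exact at $P_1$. Thus the homology at $P_1$ is supported in dimension at most one, and it has no $H^2$. The image of $P_2$ has no $H^2$ either, since $H^2(\cO(-2))=0$. So the kernel of $P_1\to P_0$ has no $H^2$, and the image of this map has no $H^1$. Therefore $V\otimes V\to H^0(\cE\otimes\cE)$ is onto. Passing to a direct summand, $\Lambda^2V\to H^0(\Lambda^2\cE)$ is onto.

Since $V$ spans $K^2$ over $K$, the sheaf $\Lambda^2\cE$ maps onto $\Lambda_K^2K^2=K$. If $\gamma$ were an isolated point of its support, this map would be onto on global sections. Then the determinants $\det(v,v')$ would span $K$, contrary to isotropy. So the support of $\Lambda^2\cE$ contains a curve through $\gamma$. The curve has degree at least $s-1$, and the fibers of $\cE$ along it have dimension at least two. Hence $e\ge2(s-1)$.
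\end{proof}

We also need the Grauert--M\"ulich theorem, in the following form. Suppose a torsion-free sheaf on $\PP^2$ restricts to $\bigoplus\cO(n_i)$ on a general line, with $n_1\ge n_i+2$ for all $i>1$. Then it has a unique saturated rank one subsheaf which restricts to $\cO(n_1)$. (Apply \cite[Theorem II.2.1.4]{OSS} to the double dual. By uniqueness, the subsheaf is defined over the ground field.)

\begin{lemma}\label{ranktwo}
Let $0\le t\le s-1$. Let $(U,V)$ be a pair in $K^2$ with gap $h\le2t-3$. Suppose that $V$ is isotropic and meets every $K$-line in dimension at most $t^2/2$. Then $\dim V\le th/2+Cs$.
\end{lemma}

\begin{proof}
We use induction on $\dim V$, and we may assume $V\neq0$. By Lemma \ref{torsion}, if $\phi(\cT)\ne0$ then $f+e\ge t$. There are three cases.

Suppose $\cG=0$. By Lemma \ref{isotropic}, $V$ lies in a $K$-line. Also $\phi(\cT)\ne0$, so $h\ge t$. Hence $\dim V\le t^2/2\le th/2$.

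Suppose $\cG\ne0$ and $\phi(\cT)\ne0$. Then $b\le h-t\le t-1$. Let $V'$ and $U'$ be the kernels of $V\to H^0(\cG)$ and $U\to H^0(\cG(-1))$. They form a pair, and $V'\ne V$. By (\ref{sections}), $\dim V/V'\le tb/2$. Since $\cG$ is torsion-free, $V'\cap zU=zU'$. So $V'/zU'$ embeds in the kernel of the surjection $V/zU\to H^0(\cG|_L)$, and the new pair has gap at most $h-b$. We conclude by induction, with no change in $C$.

Suppose finally that $\phi(\cT)=0$. Then $\phi$ factors through $\cG$, and $V\subset H^0(\cG)$. If every $b_i\le t-1$, we are done by (\ref{sections}). Otherwise, say $b_1>t-1$, so that $b-b_1<t-2$. The Grauert--M\"ulich theorem gives a saturated subsheaf $\cL=I(b_1-1)$ of $\cG$, where $I$ is an ideal sheaf of finite colength. As in (\ref{sections}), $h^0(\cG/\cL)\le t(b-b_1)/2$. It remains to see that
$$\dim\bigl(V\cap H^0(\cL)\bigr)\le tb_1/2+Cs.$$
If $\phi(\cL)$ lies in a $K$-line, then this dimension is at most $t^2/2\le tb_1/2+s$. If not, then $\cL$ needs two generators at $\gamma$, and so $I\subset I_\gamma$. Now (\ref{hilbert}) gives $h^0(\cL)\le(b_1-t)_+^2+Cs$. This suffices because $b_1\le2t$.
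\end{proof}

\begin{proof}[Proof of part 2 of the Main Lemma]
The intersections of the $V_j$ with a $K$-line form a chain. By part 1, they have dimension at most $t_j^2/2$, where $t_j=(s-j+C_1)_+$ and $C_1$ is an integer. In particular $V_j=0$ for $j\ge s+C_1$.

Put $E_j=\dim V_j-t_j^2$. For $j\le C_1+1$ we have $E_j\le Cs$, because $\dim V_j\le d$. For $j\ge C_1+1$, apply Lemma \ref{ranktwo} to $(V_{j+1},V_j)$ with $t=t_j$. Either the gap exceeds $2t_j-3$, and then $E_{j+1}\le E_j+3$, or else $E_j\le Cs$, and then $E_{j+1}\le Cs+2s$. There are at most $s$ steps to take, so $E_j=O(s)$ throughout.
\end{proof}

\section{Lower bounds based on normal vector fields}

In this section $k=n-2$, and we work over $\CC$.

\begin{thmone} (Lower bounds)
If any $p$ points of $\PP^n$ lie on an effective cycle of codimension two and degree at most $d$, then
$$p\le d^{n/2}/n!+Cd^{(n-1)/2}.$$
\end{thmone}

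We begin with some reductions. There are finitely many ways to divide the points and the degree among the components of a cycle, and one of them occurs for a Zariski dense set of $p$-tuples. The right-hand side is superadditive in $d$, since $n\ge3$. So we may assume that $p$ general points lie on an irreducible variety of degree exactly $d$. We may also assume that $s=\sqrt d\ge100$, because $2p\le\dim Ch_d$.

By resolving a generic member, we obtain a smooth projective family $\mathcal X\to W$ with smooth irreducible base and irreducible fibers, and a map $\mathcal X\to\PP^n$. It sends each fiber birationally onto a variety of degree $d$, and the $p$-fold fiber power of $\mathcal X$ dominates $(\PP^n)^p$. Fix a general fiber $X$, with image $Z$. Choose general affine coordinates $t_1,\dots,t_k,x,y$. The fields $\partial_x,\partial_y$ trivialize the normal bundle of $Z$ on an open set. So the tangent vectors to $W$ give a complex vector space of normal vector fields
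$$T\subset\CC(Z)^2.$$
We use two properties of $T$.

\vskip3pt
(A) We have $\dim T\ge2p$, and the image of $T$ under any non-zero $\CC(Z)$-linear map $\CC(Z)^2\to\CC(Z)$ has dimension at least $p$.

(B) If $v,v'\in T$, then $\det(v,v')\,dt_1\wedge\dots\wedge dt_k$ is a section of $\omega_X(n+1)$, where we twist by the hyperplane at infinity.
\vskip3pt

Property (A) holds because, by generic smoothness, $T$ maps onto the sum of the normal spaces at $p$ general points of $Z$. For (B), pull the section $dt\wedge dx\wedge dy$ of $\omega_{\PP^n}(n+1)$ back to $\mathcal X$, contract with local lifts of the two tangent vectors, and restrict to $X$.

Now we cut $Z$ with the generic plane $t_i=u_{i0}+u_{i1}x+u_{i2}y$, $1\le i\le k$. Let $K_0=\CC(u_{il})$, and let $K$ be obtained from $\CC(Z)$ by adjoining the $2k$ variables $u_{i1},u_{i2}$. We embed $K_0$ in $K$ by $u_{i0}=t_i-u_{i1}x-u_{i2}y$. Then $K=K_0(x,y)$ has degree $d$ over $K_0$. The derivations $\partial_{il}=\partial/\partial u_{il}$ of $K_0$ extend uniquely to commuting derivations of $K$. The partial derivatives of $K$ over $\CC(Z)$ with respect to $u_{i1}$ and $u_{i2}$ are
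$$\xi_{i1}=\partial_{i1}-x\partial_{i0},\qquad \xi_{i2}=\partial_{i2}-y\partial_{i0},$$
as one checks on $K_0$. Their common kernel is $\CC(Z)$.

The first lemma is a form of Laudal's lifting theorem \cite{Lau}.

\begin{lemma}
If $(*)$ fails, then $Z$ lies on a hypersurface of degree less than $s$.
\end{lemma}

\begin{proof}
Let $G\in\CC[u,\mathsf x,\mathsf y]$ be irreducible, of degree $\sigma<s-1$ in $\mathsf x,\mathsf y$, with $G(u,x,y)=0$. Applying $\xi_{i1}$, we see that $G'=\partial_{i1}G-\mathsf x\,\partial_{i0}G$ also vanishes at $(x,y)$. This point has $d>\sigma(\sigma+1)$ conjugates over $K_0$, so $G$ divides $G'$ by B\'ezout's theorem. But $G'$ has smaller degree in $u$, so $G'=0$. The same holds for $\xi_{i2}$. Hence $G$ is obtained from a polynomial $P(t,\mathsf x,\mathsf y)$ by substituting $t_i=u_{i0}+u_{i1}\mathsf x+u_{i2}\mathsf y$. This $P$ has degree $\sigma$ and vanishes on $Z$.
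\end{proof}

In this case $p\le(s+n)^n/n!$, because $Z$ contains $p$ general points, and we are done. So from now on we assume $(*)$.

For a multi-index $\beta$, let $D^\beta=\prod_i\partial_{i0}^{\beta_i}$. For $v=\sum g_m\otimes v_m\in K_0\otimes_\CC T$, put
$$J_\beta(v)=\sum_m g_mD^\beta v_m\in K^2.$$
These are the derivatives of $v$ at the point where the plane meets $Z$. Let $T_j$ be the space of $v$ with $J_\beta(v)=0$ for all $|\beta|<j$. Let $L_j$ be the $K_0$-span of the $J_\beta(v)$ with $v\in T_j$ and $|\beta|=j$. Thus $L_0=K_0T$. The proof of the next lemma varies the linear section, as in Green's restriction theorem \cite{Gre}.

\begin{lemma}\label{jets}
The $L_j$ form a chain, and
$$\dim_\CC T\le\sum_{j\ge0}\binom{j+k-1}{k-1}\dim L_j.$$
The same holds for any finite-dimensional subspace of $\CC(Z)$ in place of $T$.
\end{lemma}

\begin{proof}
Write $(\ell_0,\ell_1,\ell_2)=(1,x,y)$, so that $\partial_{il}v_m=\ell_l\partial_{i0}v_m$. Let $\partial_{il}$ act on $K_0\otimes T$ through the first factor. By the Leibniz rule,
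$$\partial_{il}J_\beta(v)=J_\beta(\partial_{il}v)+\ell_lJ_{\beta+e_i}(v)+\cdots,$$
where the omitted terms are $K$-multiples of $J_{\beta'}(v)$ with $|\beta'|\le|\beta|$. Let $v\in T_{j+1}$. Taking $|\beta|<j$, we find that $\partial_{il}v\in T_j$. Taking $|\beta|=j$, we find that $\ell_lJ_{\beta+e_i}(v)\in L_j$. So $RL_{j+1}\subset L_j$.

The space $\bigcap T_j$ is preserved by every $\partial_{il}$. Its reduced echelon basis therefore has constant coefficients and lies in $T$. Since $J_0$ is injective on $T$, we get $\bigcap T_j=0$. Finally, $T_j/T_{j+1}$ embeds in a sum of copies of $L_j$, one for each $\beta$ with $|\beta|=j$.
\end{proof}

Define $\kappa\in K^*$ by $dt_1\wedge\dots\wedge dt_k=\kappa\,du_{10}\wedge\dots\wedge du_{k0}$ on $Z$, with $u_{i1},u_{i2}$ held fixed. On $K^2$ we have the symplectic form
$$\langle v,v'\rangle=\operatorname{Tr}_{K/K_0}\bigl(\kappa\det(v,v')\bigr).$$

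\begin{lemma}\label{abel}
We have $\langle L_3,L_0\rangle=0$, and hence $\langle L_4,RL_0\rangle=0$.
\end{lemma}

\begin{proof}
For general values of $u_{i1},u_{i2}$, the functions $u_{i0}$ define a linear projection whose center misses $Z$, and so a generically finite morphism $X\to\PP^k$. Traces of holomorphic top forms are holomorphic (Abel's theorem; see \cite{Gri}). By (B), for $v_m,v'\in T$ the form $\langle v_m,v'\rangle\,du_{10}\wedge\dots\wedge du_{k0}$ is a section of $\omega_{\PP^k}(n+1)=\cO(2)$. So $\langle v_m,v'\rangle$ is a polynomial of degree at most two in the $u_{i0}$.

Let $v=\sum g_m\otimes v_m\in T_3$ and $|\beta|=3$. Derivations commute with the trace, and the lower derivatives of $v$ vanish. Therefore
$$\langle J_\beta(v),v'\rangle=\sum_m g_mD^\beta\langle v_m,v'\rangle=0.$$
The second statement follows from $RL_4\subset L_3$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem 1]
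Note that
$$\sum_{0\le j\le s+C}\binom{j+k-1}{k-1}\bigl((s-j)^2+Cs\bigr)=\frac{2s^n}{n!}+O(s^{n-1}).$$
The space $L_4$ is isotropic. Suppose that it meets every $K$-line in dimension at most $d/2$. Then part 2 of the Main Lemma applies to $L_4\supset L_5\supset\cdots$, and the first four $L_j$ have dimension at most $2d$. Lemma \ref{jets} and (A) give $2p\le2s^n/n!+O(s^{n-1})$.

Suppose instead that $\dim(L_4\cap\Lambda)>d/2$ for some $K$-line $\Lambda$. Our form pairs $\Lambda$ perfectly with $K^2/\Lambda$. By Lemma \ref{abel}, the image of $RL_0$ in $K^2/\Lambda$ has dimension less than $d/2$.

Let $\xi$ be one of the $\xi_{il}$. It kills $T$ and maps $K_0$ into $R$, so $\xi L_0\subset RL_0$. The map $\Lambda\to K^2/\Lambda$ induced by $\xi$ is $K$-linear, so it is zero or injective. It sends $L_4\cap\Lambda$ into a space of smaller dimension, so it is zero. Thus every $\xi$ preserves $\Lambda$. Hence every $\xi$ kills the slope of $\Lambda$, and $\Lambda$ is defined over $\CC(Z)$.

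Let $\bar T\subset\CC(Z)$ be the image of $T$ modulo $\Lambda$. By (A), $\dim\bar T\ge p$. The chain of $\bar T$ starts with the image of $L_0$, which has dimension less than $d/2$. Part 1 of the Main Lemma and Lemma \ref{jets} give $p\le s^n/n!+O(s^{n-1})$.
\end{proof}

We pass to other varieties by dividing the points among small balls, much as in the lower bounds of \cite{Gro} and \cite{LMN}.

\begin{proof}[Proof of Theorem 2]
Let $N=\deg M$, and let $\pi:M\to\PP^n$ be a finite linear projection. We may assume that it is a trivial $N$-sheeted covering over a ball $\Omega$ around $0\in\CC^n$. Take $\lfloor p/N\rfloor$ general points $z_l\in\CC^n$. For small $\epsilon$, let $Z_\epsilon$ be a cycle of degree at most $d_M(p)$ through all the preimages of the points $\epsilon z_l$. In $\epsilon^{-1}\Omega$, the algebraic cycle $\epsilon^{-1}\pi_*Z_\epsilon$ is a sum of $N$ effective analytic cycles, one from each sheet. Each of them contains all the $z_l$.

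Let $\epsilon\to0$ along a subsequence. The algebraic cycles converge in the Chow variety. By Bishop's compactness theorem, each of the $N$ summands converges to an effective analytic cycle in $\CC^n$ through the $z_l$. These limits add up to an algebraic cycle of degree at most $d_M(p)$, so each is algebraic. Therefore
$$d_M(p)\ge N\,d_{\PP^n}(\lfloor p/N\rfloor)\ge N(n!\,p/N)^{2/n}-O(p^{1/n}).$$

The upper bound is standard \cite{Le}. Two general sections of $\cO_M(m)$ cut out a smooth variety of degree $Nm^2$. Since $H^1(\cO_M(-m))=0$, they span the sections vanishing on it. So it contains $h^0(\cO_M(m))-2$ points which impose independent conditions. Every nearby tuple of points determines a nearby pencil, and so lies on a complete intersection. Hence $d_M(p)\le Nm^2$ whenever $p\le h^0(\cO_M(m))-2=Nm^n/n!+O(m^{n-1})$.
\end{proof}

\section{Lower bounds based on Hausdorff content}

We return to real cycles of any dimension $k$, and prove the following.

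\begin{thmthree} (Lower bounds)
For every non-empty finite set $S$ of towers, $\VV(x_S)\gtrsim w(S)$.
\end{thmthree}

Each tower will force a cycle to contain a piece of a certain shape, and pieces of different shapes will be nearly disjoint. We start with the class $a$. Write $\mu_z$ for the volume measure of a cycle $z$, and $|\nu|$ for the total mass of a measure.

\begin{lemma}\label{content}
The class $a$ is carried by a closed set $\mathcal C\subset Z(k,n)$ with the following property. For each $z\in\mathcal C$ of finite volume, there is a measure $\nu\le\mu_z$ with $|\nu|\gtrsim1$ and $\nu(B(b,r))\le r^k$ for all balls.
\end{lemma}

\begin{proof}
The \emph{content} of a rectifiable $j$-chain is the infimum of $\sum r_i^j$ over families of balls $B(b_i,r_i)$ which cover almost all of it. Content is subadditive and $\lesssim$ volume. For $1\le j<n$, a relative $j$-cycle of content $\epsilon$ bounds a chain of content $\lesssim\epsilon$. To see this, push the cycle out of $B$ along the rays from a point $o\in B(0,\frac12)$. The shadow of $B(b_i,r_i)$ has $(j+1)$-dimensional content $\lesssim r_i^j|b_i-o|^{-j}$, and we average over $o$. The same average shows that the filling has finite volume.

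Let $\mathcal C$ be the set of cycles all of whose fillings have content at least $\epsilon$. It is closed, since the infimal content of a filling is Lipschitz in the flat distance. To see that it carries $a$, we follow Gromov's argument as given in \cite[Section 2]{Gu}. Approximate a $c$-cycle in the complement of $\mathcal C$ by a complex of cycles $\Delta\mapsto G(\Delta)$, in which simplices of positive dimension go to chains of tiny volume. By induction on $\dim\Delta<c$, choose chains $G'(\Delta)$ of content $\lesssim\epsilon$ with $\partial G'(\Delta)=G(\Delta)+G'(\partial\Delta)$. For a $c$-simplex, $G(\Delta)+G'(\partial\Delta)$ is a relative $n$-cycle of content $\lesssim\epsilon$. It vanishes if $\epsilon=\epsilon(n)$ is small. Summing over $\Delta$, we see that the family does not sweep out $B$.

Each $z\in\mathcal C$ has content $\gtrsim1$. Now we use Frostman's construction. Start with $\mu_z$ and go up through the dyadic cubes from side $2^{-l}$. On each cube of side $r$ with mass more than $r^k$, scale the measure down to mass $r^k$. The final mass is $\sum r^k$ over the maximal cubes where this happened, plus the volume of the rest of $z$. So it is $\gtrsim$ the content. Take a weak limit as $l\to\infty$ and divide by a constant.
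\end{proof}

Next we construct well-spread families of points. We use the convex bisections and the projection functionals of \cite[Section 4]{Gu}. The difference is that the cuts are chosen from generic subspaces, so that very few of them can go across the short directions of a thin piece.

\begin{lemma}\label{spread}
Let $0\le i<c$, $m=n-i$ and $N=2^Q$. There is a continuous map $b:(S^i)^Q\to B$ with the following property. Every tree has a subset of at least $N/2$ points, of which $\lesssim Nr^m$ are mapped into any ball of radius $r\ge N^{-1/m}$.
\end{lemma}

\begin{proof}
Let $G$ be a large integer, and let $E_1,\dots,E_G\subset\RR^n$ be generic subspaces of dimension $i+1$. Meeting a given subspace $\Pi$ of dimension less than $m$ is a condition of positive codimension on $E_l$. By counting dimensions, no such $\Pi$ meets more than $n^2$ of the $E_l$ non-trivially. By compactness, there is $\delta>0$ such that no $\Pi$ makes an angle less than $\delta$ with more than $n^2$ of them.

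Extend the sequence $E_l$ periodically, and identify $S^i$ with the unit sphere of each. Given $\theta\in(S^i)^Q$, start with $B$. At step $l$, bisect the volume of the current convex body by a hyperplane normal to $\theta_l\in E_l$, and keep the half into which $\theta_l$ points. Let $b(\theta)$ be the centroid of the last body. A tree gives a nested sequence of partitions of $B$, with $2^t$ pieces at depth $t$.

For a convex body $P$, let $R_1\le\dots\le R_n$ be the axes of its John ellipsoid, and let $\pi_j(P)$ be the mean volume of its $j$-dimensional projections. For a large number $\beta$, put
$$f_j(P)=\Bigl(\frac{\pi_{n-j}(P)}{\operatorname{Vol}P}\Bigr)^{1/j}\asymp(R_1\cdots R_j)^{-1/j},\qquad\Phi(P)=\max_{1\le j\le m}\beta^jf_j(P).$$
At depth $t$ we have $f_m\lesssim2^{t/m}$. If the maximum is attained at $j<m$, then comparison with the neighboring terms gives $R_{j+1}\gtrsim\beta^2R_j$ \cite[Lemma 4.8]{Gu}.

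Fix a piece $P$ at depth $t$. Its descendants in the next $G$ generations have the same $R_l$ as $P$, up to a factor depending on $G$. Suppose that for some descendant $P'$ at depth $t+G$ the maximum is attained at $j<m$. Then $R_{j+1}(P)/R_j(P)\ge\beta^2/C(G)$. Let $\Pi$ be the span of the $j$ shortest axes of $P$. When a piece $P''$ is cut along a section $\Sigma$, the values of $\pi_{n-j}$ on the two halves add up to $\pi_{n-j}(P'')+\pi_{n-j}(\Sigma)\le2\pi_{n-j}(P'')$. If the normal makes an angle at least $\delta$ with $\Pi$, then the projection of $\Sigma$ to $\Pi^\perp$ lies in a slab of width $\lesssim R_j/\delta$. In that case
$$\pi_{n-j}(\Sigma)\le C\delta^{-1}R_jR_{j+2}\cdots R_n\le G^{-1}\pi_{n-j}(P''),$$
provided $\beta$ is large in terms of $G$ and $\delta$. This holds in all but $n^2$ of the generations. So $\sum_{P'}\pi_{n-j}(P')\le3\cdot2^{n^2}\pi_{n-j}(P)$, and the mean of $f_j(P')$ is $\lesssim f_j(P)$. Altogether, the mean of $\Phi(P')$ is at most
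$$C\Phi(P)+C\beta^m2^{(t+G)/m},$$
where $C$ does not depend on $G$ or $\beta$. Fix $G$ with $2^{G/m}\ge2C$, and then fix $\beta$. By induction, the mean of $\Phi$ at depth $Q$ is $\lesssim N^{1/m}$.

So at least half of the final pieces have $R_1\gtrsim N^{-1/m}$. They also have $R_n\lesssim1$ and $\prod R_l\asymp1/N$. For $N^{-1/m}\le r\le1$, the part of such a piece within distance $r$ of its centroid has volume $\gtrsim\prod\min(R_l,r)\gtrsim r^i/N$. The pieces have disjoint interiors, so a ball of radius $r$ contains $\lesssim Nr^{n-i}$ of their centroids.
\end{proof}

Now we describe the shapes. For $\lambda=(\lambda_1\le\dots\le\lambda_c)$ with $\lambda_1\ge1$, put
$$g_\lambda(r)=r^{n-c}\prod_{j=1}^c\max(1,\lambda_jr).$$
Suppose that $K$ and the $\lambda_j$ are powers of two. We call a measure $\nu$ on $\RR^n$ \emph{$(\eta,K)$-adapted} to $\lambda$ if it obeys three rules.

\vskip3pt
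Rule 1. Each dyadic cube of side $r\le1$ has mass at most $g_\lambda(r)$.

Rule 2. $|\nu|\ge\eta\,g_\lambda(1)$.

Rule 3. If $r=K/\lambda_j\le1$, then at most $\eta^{-1}g_\lambda(1)/g_\lambda(r)$ dyadic cubes of side $r$ have positive mass.

\begin{lemma}\label{telescope}
Let $K\ge2\cdot4^c\eta^{-2}$. Suppose that for each $\lambda$ in a finite set, the finite measure $\mu$ dominates a measure which is $(\eta,K)$-adapted to $\lambda$. Then $\sum_\lambda g_\lambda(1)\le C(n,\eta,K)|\mu|$.
\end{lemma}

\begin{proof}
We use induction on $c$, with $n$ fixed and $k=n-c$. Rule 2 handles the case $c=0$. It also handles the boundedly many $\lambda$ with $\lambda_c<K$, which we discard.

For a dyadic cube $Q$ of side at least $r$, let $\varphi_r(Q)$ be the largest mass of a measure below $\mu|_Q$ which gives mass at most $\ell^k$ to each dyadic cube of side $\ell\le r$. This is additive in $Q$ and decreasing in $r$. For dyadic $r\le1/K$, let $\mu_r$ be uniform on each dyadic cube $Q$ of side $Kr$, with mass $\varphi_r(Q)-\varphi_{Kr}(Q)$ there. The total masses telescope:
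$$\sum_r|\mu_r|\le|\mu|\log_2K.$$

Let $\nu\le\mu$ be adapted to $\lambda$, and let $r=1/\lambda_c$. Let $\nu'$ be uniform on each $Q$ of side $Kr$, with mass $(\nu(Q)-(Kr)^k)_+$ there. We have $\nu(Q)\le\varphi_r(Q)$ by Rule 1, and $\varphi_{Kr}(Q)\le(Kr)^k$. So $\nu'\le\mu_r$. Since $g_\lambda(Kr)\ge K(Kr)^k$, Rule 3 gives
$$|\nu|-|\nu'|\le g_\lambda(1)/(\eta K)\le\eta\,g_\lambda(1)/2.$$

Let $\lambda'$ be $\lambda$ without its last entry. Then $g_{\lambda'}(\ell)=rg_\lambda(\ell)$ for $\ell\ge r$. Hence $r\nu'$ is $(\eta/2,K)$-adapted to $\lambda'$. (Below scale $Kr$, Rule 1 holds because $\nu'$ is uniform and $g_{\lambda'}(\ell)/\ell^n$ is non-increasing.) The inductive hypothesis for $r\mu_r$ bounds the sum of $g_\lambda(1)$ over $\lambda_c=1/r$ by a constant times $|\mu_r|$. Now we sum over $r$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem 3]
Let $F:X\to Z(k,n)$ detect $x_S$, with finite volumes, and rescale it to the ball of radius $2n$. Let $K$ be a power of two, to be chosen later. Fix $q\in S$, let $\lambda$ be given by (\ref{lambda}), and write $g=g_\lambda$.

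Read the word $Sq_0^{Q_0}\cdots Sq_{c-1}^{Q_{c-1}}$ from left to right. Start with radius $1$, and multiply the radius by $2^{-1/(n-i)}$ at each letter $Sq_i$. After $t$ letters, the radius $r$ obeys $g(r)=2^{-t}g(1)$. Cut the word into $L\le2c$ blocks, each a power of a single $Sq_i$. Let $1=r_0>\dots>r_L=1/\lambda_c$ be the radii at the ends of the blocks. We can arrange that each number $K/\lambda_j\le1$ is within a factor 2 of some $r_l$. Let $b_l$ be the map of Lemma \ref{spread} for block $l$, and put
$$b(\theta_1,\dots,\theta_L)=\sum_l r_{l-1}b_l(\theta_l).$$
The set of $(\theta,x)$ with $F(x)_{b(\theta),r_L}\in\mathcal C$ carries $a$. We apply Lemma \ref{trees} and intersect the resulting carriers over $q\in S$. This gives a single cycle $z=F(x)$, and a tree for each $q$, such that $z_{b(\theta),r_L}\in\mathcal C$ for every $\theta$ in the tree.

Prune the tree block by block, keeping the subsets from Lemma \ref{spread}. At least $2^{-L}q_c$ points remain. Any ball of radius $r\in[r_l,1]$ contains $\lesssim g(r)/g(r_l)$ of the remaining partial sums of length $l$. This follows by induction on $l$. For $r\le r_{l-1}$, only boundedly many partial sums of length $l-1$ are close enough to contribute, and Lemma \ref{spread} applies to each. For $r\ge r_{l-1}$, we multiply the inductive bound by the number $g(r_{l-1})/g(r_l)$ of continuations.

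In particular, the remaining balls $B(b(\theta),r_L)$ have bounded overlap. In each, Lemma \ref{content} gives a measure of mass $\asymp r_L^k=g(r_L)$. Add these measures and divide by a constant. We get $\nu\le\mu_z$ with $|\nu|\gtrsim g(1)$, which gives mass $\lesssim g(r)$ to each ball of radius $r\le1$. Its support is covered by $g(1)/g(r_l)$ balls of radius $\lesssim r_l$, for each $l$.

Round each $\lambda_j$ down to a power of two. Then a constant multiple of $\nu$ is $(\eta,K)$-adapted to the rounded sequence, where $\eta\gtrsim1$ does not depend on $K$. Each rounded sequence comes from boundedly many towers. We choose $K$ as in Lemma \ref{telescope} and conclude that $w(S)\lesssim|\mu_z|$.
\end{proof}

\section{Families of complete intersections}

For a sequence $q=(q_1,\dots,q_c)$, write $\Sigma_j(q)=q_1+\dots+q_j$.

\begin{lemma}\label{family}
Let $d_1\le\dots\le d_c$ and $q_1,\dots,q_c$ be positive integers. Suppose that $q_j$ is at most the number of monomials $x_1^{e_1}\cdots x_n^{e_n}$ of degree at most $d_j$ with $e_i<d_i$ for all $i\le j$. Then there is a closed manifold $Y$ of dimension $\Sigma_c(q)$ and a family $F:Y\to Ch_{d_1\cdots d_c}(\RR)$ with the following properties.

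1. For each $j$, there is a semialgebraic family of sets of dimension at most $n-j$, with at most $\Sigma_j(q)$ parameters, such that the real points of each $F(y)$ lie in one of the sets.

2. If every $q_j=p$, then $\langle a^p,[Y]\rangle=1$. If $q$ is a tower, then $\langle x_q,[Y]\rangle=1$.
\end{lemma}

\begin{proof}
Choose general real polynomials $f^0_j$ of degree $d_j$ vanishing at the origin. By Bertini's theorem, $W_j=\{f_1^0=\dots=f_j^0=0\}$ is a smooth irreducible complete intersection. The number of monomials in the statement is its Hilbert function in degree $d_j$. So we can choose a $q_j$-dimensional space $V_j$ of real polynomials of degree at most $d_j$, containing $1$, which restricts injectively to $W_j$. Real neighborhoods of the origin in $W_j$ are Zariski dense, so $V_j$ restricts injectively to them too.

Let $P_j$ be the projective space of $\RR f_j^0\oplus V_j$. Taking the common zero cycle defines a rational map from $\prod P_j$ to the Chow variety, which is regular near $f^0$. By Hironaka's theorem, we can resolve it by blowing up smooth real centers away from $f^0$. Let $Y$ be the real locus of the result, and let $F$ be the resolved map. The honest complete intersections are dense in $Y$. Therefore, if $y$ lies over $(f_1,\dots,f_c)$, then all the $f_j$ vanish on $F(y)$. Also, $F(y)$ lies in a limit of codimension $j$ cycles $\{f_1=\dots=f_j=0\}$. Taking the closure of a semialgebraic set in the Chow variety does not raise its dimension, so property 1 holds.

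For property 2, fix a small ball $H$ around the origin and a generic $f\in\prod(f_j^0+V_j)$ near $f^0$. Then $f$ is a submersion on $H$, the set $H_j=H\cap\{f_1=\dots=f_j=0\}$ is connected, and $V_j$ restricts injectively to $H_j$. Put $H_0=H$ and $Y_0=Y$, and let $Y_j$ be the fiber of $Y$ over $(f_1,\dots,f_j)$. By Sard's theorem, $f_j$ is a regular value of $Y_{j-1}\to P_j$. The fiber $Y_c$ is a single point $y_0$. We will construct classes
$$A_j\in H^{c-j}(Y_j\times H_j,\ Y_j\times H_j\setminus\cN),$$
starting from the class $A_0=A$ of (\ref{support}). Let $a_j\in H^{c-j}(Y_j)$ be the restriction of $A_j$ to $Y_j\times\{b\}$. It does not depend on $b\in H_j$.

Let $O$ be a small convex neighborhood of $0$ in $V_j$. The part of $Y_{j-1}$ over $f_j+O$ is a product $O\times Y_j$. In $O\times Y_j\times H_j$, the set $\cN$ lies in $\{(g,y,b):g(b)=0\}$. Let $I\subset O$ be a small interval of constant polynomials. Then $\cN$ meets $I\times Y_j\times H_j$ only over $0\in I$. By the K\"unneth theorem, $A_{j-1}$ restricts there to $\omega\times A_j$, where $\omega$ generates $H^1(I,I\setminus0)$. This defines $A_j$.

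We claim that for every composition $\Psi$ of the operations $Sq^i$,
\begin{equation}\label{localize}
\langle(\Psi a_{j-1})^{q_j},[Y_{j-1}]\rangle=\langle(\Psi a_j)^{q_j},[Y_j]\rangle.
\end{equation}
Choose points $b_1,\dots,b_{q_j}\in H_j$ such that the values $g(b_l)$ are coordinates on $V_j$. We lift the $l$-th factor on the left to a relative class, using the restriction of $A_{j-1}$ to $Y_{j-1}\times\{b_l\}$. The only element of $P_j$ which vanishes at all the $b_l$ is $f_j$. So the product is supported on $Y_j$, and we can compute it in $O\times Y_j$. There the restriction at $b_l$ has the form $\omega_l\times u$, where $\omega_l$ generates $H^1(O,\{g(b_l)\ne0\})$. Restricting to $I$ shows that $u=a_j$. The positive Steenrod squares of $\omega_l$ vanish, so $\Psi(\omega_l\times a_j)=\omega_l\times\Psi a_j$. The product of the $\omega_l$ generates $H^{q_j}(O,O\setminus0)$. This proves (\ref{localize}).

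Next we check that $a_c=1$. Fix $b_0\in H_c$. Near $(y_0,b_0)$, the set $\cN$ is a submanifold of codimension $c$, and adding constants to $f$ gives a normal disk. The level sets of the submersion $f$ sweep out a small ball around $b_0$ once. So $A$ is the Thom class of $\cN$ near this point. Each $I\times Y_j\times H_j$ is transverse to $\cN$ there, since the constant terms of $f_j,\dots,f_c$ can still vary. By induction, $A_j$ is locally the Thom class of $\cN\cap(Y_j\times H_j)$. For $j=c$ this says that $a_c=1$.

If every $q_j=p$, we apply (\ref{localize}) $c$ times with $\Psi$ the identity. If $q$ is a tower, let $\Psi_j$ be the composition of operations $Sq^i$ which acts on classes of degree $c$ as $Sq_j^{Q_j}\cdots Sq_{c-1}^{Q_{c-1}}$. Then $x_q=(\Psi_1a)^{q_1}$, and $\Psi_c$ is the identity. On classes of degree $c-j$, each lower index drops by $j$. So for $j<c$ we have $(\Psi_ja_j)^{q_j}=(\Psi_{j+1}a_j)^{q_{j+1}}$. Again we apply (\ref{localize}) $c$ times.
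\end{proof}

\begin{thmone} (Upper bounds)
If $p\le\binom{m+n}{n}-c$, then $\DD(a^p)\le m^c$.
\end{thmone}

\begin{proof}
Take every $d_j=m$ and every $q_j=p$ in Lemma \ref{family}.
\end{proof}

With $c=2$, this bound, (\ref{dD}) and Section 3 prove Theorem 1.

Now let $q$ be a tower, and take $d_j=\lceil n\lambda_j\rceil$. Counting the monomials with $e_i<\lambda_{\min(i,j)}$ and using (\ref{lambda}), we see that Lemma \ref{family} applies. Let $y_q\in H_*(Z(k,n))$ be the image of $[Y]$. It is represented by real algebraic cycles of degree at most $(n+1)^cw(q)$, and $\langle x_q,y_q\rangle=1$. This already recovers all the upper bounds of \cite[Theorem 2]{Gu}. To detect sums of monomials, we need to control the other pairings. Put $\Sigma_j(S)=\sum_{q\in S}\Sigma_j(q)$.

\begin{lemma}\label{triangular}
If $\langle x_S,y_q\rangle\ne0$, then $\Sigma_j(S)\le\Sigma_j(q)$ for every $j$.
\end{lemma}

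\begin{proof}
Suppose that $\Sigma_j(S)>\Sigma_j(q)$. For $q'\in S$, write $x_{q'}=Sq_0^{Q'_0}\cdots Sq_{j-1}^{Q'_{j-1}}u_{q'}$, and let $\Theta_{q'}$ be the product of spheres for this initial word. A tree in $\Theta_{q'}$ has $q'_j$ points. The trees form a semialgebraic family of dimension
$$\sum_{i<j}i\,(q'_{i+1}-q'_i)=jq'_j-\Sigma_j(q').$$
Choose polynomial maps $b_{q'}:\Theta_{q'}\to H$ generically among those of degree at most $q'_j$. The values of such a map at any $q'_j$ distinct points can be varied independently. So it is a condition of codimension at least $j\sum_{q'}q'_j$ that given trees, one for each $q'$, are all mapped into a given set of dimension $n-j$. The trees and the sets in property 1 together depend on at most $j\sum_{q'}q'_j-\Sigma_j(S)+\Sigma_j(q)$ parameters, which is fewer. Hence no $F(y)$ contains the image of a tree for every $q'\in S$.

By (\ref{support}), the set $\{(\theta,y):b_{q'}(\theta)\in F(y)\}$ carries $a$, and so it carries $u_{q'}$. By Lemma \ref{trees}, the class $x_S$ is carried on $Y$ by the empty set.
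\end{proof}

\begin{thmthree} (Upper bounds)
If $x_S$ occurs in the expansion of $\alpha$, then $\DD(\alpha)\lesssim w(S)$.
\end{thmthree}

\begin{proof}
Let $z_S$ be the basis of homology dual to the $x_S$. Since $\langle\alpha,z_S\rangle=1$, it suffices to represent $z_S$ in degree $\lesssim w(S)$.

Addition of cycles defines a product on homology, under which algebraic degrees add. The class $a$ is primitive, and so is each $x_q$. Hence, for any homology classes $h_1,\dots,h_r$,
\begin{equation}\label{product}
\langle x_S,h_1\cdots h_r\rangle=\sum_{S=S_1\sqcup\dots\sqcup S_r}\ \prod_l\langle x_{S_l},h_l\rangle.
\end{equation}
In particular $z_S=\prod_{q\in S}z_{\{q\}}$. So it suffices to represent $z_{\{q\}}$ in degree $\lesssim w(q)$.

Put $y_S=\prod_{q\in S}y_q$, and suppose that $\langle x_{S'},y_S\rangle\ne0$. By (\ref{product}) and Lemma \ref{triangular}, $\Sigma_j(S')\le\Sigma_j(S)$ for all $j$, and $|S'|\ge|S|$. If all of these are equalities, then in a non-zero term of (\ref{product}) the part paired with $y_q$ must be $\{q\}$. So in that case $S'=S$. For the same reason $\langle x_S,y_S\rangle=1$. The matrix of pairings is therefore triangular with ones on the diagonal, when the sets are ordered by $\sum_j\Sigma_j(S)-|S|$. Inverting it, we write $z_{\{q\}}$ as a sum of classes $y_S$ with $\Sigma_j(S)\le\Sigma_j(q)$ for all $j$.

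Every tower $q'$ in such a set $S$ has $q'_j\le cq_j$. We can rewrite (\ref{lambda}) as
$$w(q')=\prod_{j=1}^c(q'_j)^{\epsilon_j},\qquad\epsilon_j=\frac{k}{(n-j)(n-j+1)}>0.$$
The $q'_j$ are powers of two, so summing a geometric series in each $j$ gives $w(S)\lesssim w(q)$. Each of these $y_S$ is thus represented in degree $\lesssim w(q)$, and so is their sum.
\end{proof}

Finally, let $\alpha$ be a non-zero class of positive degree, and let $w$ be the least weight $w(S)$ of a monomial in it. A family which detects $\alpha$ detects one of its monomials, so $\VV(\alpha)\gtrsim w$ by Section 4. Together with Lemma 1.1 and the upper bounds, this gives
$$\VV(\alpha)\lesssim\DD(\alpha)\lesssim w\lesssim\VV(\alpha),$$
which proves Theorem 3.

\begin{thebibliography}{LMN}

\bibitem[A]{A} F. Almgren, The homotopy groups of the integral cycle groups, Topology 1 (1962).

\bibitem[BH]{BH} A. Borel and A. Haefliger, La classe d'homologie fondamentale d'un espace analytique, Bull. Soc. Math. France 89 (1961).

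\bibitem[CM]{CM} O. Chodosh and C. Mantoulidis, The $p$-widths of a surface, Publ. Math. IH\'ES 137 (2023).

\bibitem[EHU]{EHU} D. Eisenbud, C. Huneke and B. Ulrich, The regularity of Tor and graded Betti numbers, Amer. J. Math. 128 (2006).

\bibitem[Fl]{Fl} W. Fleming, Flat chains over a finite coefficient group, Trans. Amer. Math. Soc. 121 (1966).

\bibitem[Gre]{Gre} M. Green, Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann, Lecture Notes in Math. 1389, Springer, 1989.

\bibitem[Gri]{Gri} P. Griffiths, Variations on a theorem of Abel, Invent. Math. 35 (1976).

\bibitem[Gro]{Gro} M. Gromov, Isoperimetry of waists and concentration of maps, Geom. Funct. Anal. 13 (2003).

\bibitem[GLP]{GLP} L. Gruson, R. Lazarsfeld and C. Peskine, On a theorem of Castelnuovo, and the equations defining space curves, Invent. Math. 72 (1983).

\bibitem[Gu]{Gu} L. Guth, Minimax problems related to cup powers and Steenrod squares, Geom. Funct. Anal. 18 (2009); arXiv:math/0702066.

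\bibitem[GL]{GL} L. Guth and Y. Liokumovich, Parametric inequalities and Weyl law for the volume spectrum, arXiv:2202.11805.

\bibitem[Lam]{Lam} T.-K. Lam, Spaces of real algebraic cycles and homotopy theory, thesis, SUNY Stony Brook, 1990.

\bibitem[Lau]{Lau} O. A. Laudal, A generalized trisecant lemma, Lecture Notes in Math. 687, Springer, 1978.

\bibitem[Law]{Law} H. B. Lawson, Algebraic cycles and homotopy theory, Ann. of Math. 129 (1989).

\bibitem[Le]{Le} B. Lehmann, Volume-type functions for numerical cycle classes, Duke Math. J. 165 (2016); arXiv:1601.03276.

\bibitem[LX]{LX} B. Lehmann and J. Xiao, Positivity functions for curves on algebraic varieties, arXiv:1607.05337.

\bibitem[LMN]{LMN} Y. Liokumovich, F. C. Marques and A. Neves, Weyl law for the volume spectrum, Ann. of Math. 187 (2018).

\bibitem[OSS]{OSS} C. Okonek, M. Schneider and H. Spindler, Vector bundles on complex projective spaces, Birkh\"auser, 1980.

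\bibitem[P]{P} D. Perrin, Courbes passant par $m$ points g\'en\'eraux de $\PP^3$, M\'em. Soc. Math. France 28--29 (1987).

\bibitem[Se]{Se} J.-P. Serre, Cohomologie modulo 2 des complexes d'Eilenberg--MacLane, Comment. Math. Helv. 27 (1953).

\bibitem[St]{St} B. Staffa, Weyl law for 1-cycles, arXiv:2410.23192.

\bibitem[W]{W} Weyl law for the $p$-width of $k$-cycles, preprint, arXiv:2612.08553.

\end{thebibliography}

\end{document}
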